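# A Liouville theorem for SLE$_\kappa$ line ensembles, $\kappa\in(0,4)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *line ensemble* is a locally finite family of disjoint bi-infinite simple curves in the plane, ordered like the integers. A random line ensemble is *Gibbs* if each curve, given the others, is an SLE$_\kappa$ in the region between its two neighbors.

For $\kappa\in(0,4)$ we determine all Gibbs line ensembles. Up to an independent rotation and dilation there is exactly one, and it is translation invariant. No stationarity, growth or moment condition is assumed. We also show that the curves cannot be labelled in a way that is compatible with resampling.

The proof rests on the resampling characterization of finitely many SLE curves and on the symmetries that it forces. In the coupling with the Gaussian free field, time-reversal changes the sign of the winding term and preserves the remaining term. This separates the two terms and gives Gaussian bounds that are uniform in the number of curves.

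## 1 Introduction

Suppose that a planar lattice model has several interfaces and that we condition on all but one of them. What remains is a single interface in a smaller domain. In the continuum this becomes the *resampling property*: given the other curves, each curve is an SLE$_\kappa$ in the domain that they leave to it.

Miller and Sheffield [MS2] showed that conditional laws of this kind determine the joint law of two curves with common endpoints. A symmetry of the conditional laws is therefore a symmetry of the pair. This was their route to the reversibility of SLE$_\kappa(\rho_1;\rho_2)$.

The resampling property is a Gibbs condition, and uniqueness for finitely many curves is a finite-volume statement. The main questions about a Gibbs condition arise in infinite volume. Does it have solutions? How many? Must they be translation invariant? This article answers these questions for infinitely many SLE curves crossing the plane. Throughout, $\kappa\in(0,4)$.

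A *line* is the image of a proper continuous injection $\mathbf R\to\mathbf C$. A *line ensemble* is a locally finite set $\Gamma$ of disjoint lines that can be enumerated as $(\eta_i)_{i\in\mathbf Z}$ so that $\eta_j$ separates $\eta_i$ from $\eta_l$ whenever $i<j<l$. The enumeration is not part of the data. We identify $\Gamma$ with the union of its lines, a closed set whose components are the lines.

The region between two disjoint lines is simply connected and has two prime ends at infinity, which we call its *ends*. For $\eta\in\Gamma$, let $\mu_\eta$ be the law of an SLE$_\kappa$ joining the ends of the region between the two neighbors of $\eta$. By reversibility, the direction of this curve does not matter. A random line ensemble is *Gibbs* if

$$\mathbf E\sum_{\eta\in\Gamma}F(\eta,\Gamma\setminus\eta)=\mathbf E\sum_{\eta\in\Gamma}\int F(\eta',\Gamma\setminus\eta)\,\mu_\eta(d\eta')\tag{1.1}$$

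for every measurable $F\ge0$. This is the resampling property, written without labels.

### 1.1 Main results

Let $N_\Gamma(z)$ be the number of lines of $\Gamma$ that separate $0$ from $z$.

**Theorem 1.1.** *There is a probability measure $\Lambda$ on line ensembles with the following properties.*

1. *A random line ensemble is Gibbs if and only if it has the law of $a^{-1}\Gamma_0$, where $\Gamma_0\sim\Lambda$ and $a$ is an independent random element of $\mathbf C\setminus\{0\}$.*
2. *$\Lambda$ is invariant under all translations and under $z\mapsto-z$ and $z\mapsto\bar z$.*
3. *If $\Gamma=a^{-1}\Gamma_0$ and $z\in\mathbf C$, then $t^{-1}N_\Gamma(tz)\to|\mathrm{Re}(az)|$ in probability as $t\to\infty$. In particular, the law of $\Gamma$ determines the law of $\pm a$.*

Thus the extremal Gibbs laws are indexed by a nonzero slope, defined up to sign. Every Gibbs line ensemble is translation invariant, although its definition involves neither a length scale nor a direction.

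The measure $\Lambda$ is a limit of finite systems. Put $b=1-\kappa/4$ and
$$S_k=\{w\in\mathbf C:0<\mathrm{Re}\,w<k+b\}.$$
Let $W_k$ be the *$k$-watermelon* in $S_k$. This is the unique system of $k$ disjoint curves from $-i\infty$ to $i\infty$ with the resampling property (Proposition 2.2). We say that $w\in S_k$ is in the *$\theta$-bulk* if $\mathrm{dist}(w,\partial S_k)\ge\theta k$.

**Theorem 1.2.** *For each $\theta>0$, the law of the closed set $W_k-w$ converges to $\Lambda$ as $k\to\infty$, uniformly over $w$ in the $\theta$-bulk.*

Our last result shows that labels have to be left out of (1.1).

**Theorem 1.3.** *There is no random enumerated line ensemble $(\eta_i)_{i\in\mathbf Z}$ such that, for every $i$, the conditional law of $\eta_i$ given $(\eta_j)_{j\ne i}$ is $\mu_{\eta_i}$.*

The proof of Theorem 1.1 has two parts. The characterization in [MS2] shows that a long block of lines in any Gibbs ensemble is a conformal image of $W_k$. The conformal map is nearly affine near a given point, so the unknown configuration outside the block acts only through a derivative and a position in $S_k$. The derivative becomes $a$. The harder part, Theorem 1.2, shows that the position is forgotten.

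### 1.2 Relation to previous work

The characterization of two curves by their conditional laws is [MS2, Theorem 4.1]. Remark 4.3 there discusses finitely many curves. For finitely many chords with distinct endpoints, see [KL] for a construction, [BPW] for uniqueness when $\kappa\le4$, and [Z2] for $\kappa\in(4,8)$.

Resampling no longer determines the law when the curves share an interior endpoint, because they can spiral [KWW, HPW]. The recent classifications [HW, CHW] concern local commutation relations for finitely many curves. We are not aware of a published construction or classification of SLE line ensembles in the plane.

For non-intersecting Brownian curves, the analogous problem was raised in [CH]. There the Gibbs property alone does not suffice. The characterization of the Airy line ensemble in [AH] assumes that the top curve is close to a parabola. For a large class of lattice height functions, the ergodic gradient Gibbs measures are described by their slopes [Sh]. Excluding states that are not translation invariant is a separate matter, settled for the planar Ising model in [A, H]. Theorem 1.1 gives both conclusions for SLE.

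Several ideas below are borrowed. The comparison of the free field couplings of a curve and of its time-reversal comes from [MS2, Section 8.1]. The use of logarithmically divergent fluctuations to restore translation invariance is the Mermin–Wagner mechanism; see [FP]. Equation (1.1) is modelled on the Campbell formula for Gibbs point processes [NZ]. Building a random planar object by composing conformal maps is in the spirit of [HL].

### 1.3 Outline

Section 2 collects the facts that we use about flow lines and bi-chordal SLE. Section 3 estimates the effect of removing one curve from $W_k$. In Section 4 we remove many curves and prove the convergence in Theorem 1.2. Section 5 shows that the limit is a Gibbs line ensemble. Theorem 1.1 is proved in Section 6 and Theorem 1.3 in Section 7.

## 2 Preliminaries

### 2.1 Flow lines in a strip

We use the constants
$$\lambda=\frac{\pi}{\sqrt\kappa},\qquad \lambda'=\frac{\pi\sqrt\kappa}{4},\qquad \chi=\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2,$$
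so that $2\lambda b=2\lambda-2\lambda'$. The covariance of the zero-boundary Gaussian free field (GFF) on $D$ is the Green's function $G_D$, normalized to behave like $-\log|z-w|$ on the diagonal. We write $G_D(\phi,\phi)$ for the variance of $(h,\phi)$, and $\mathrm{CR}$ for conformal radius.

Consider a domain with two ends, one of whose sides has been designated as the left side. A *strip map* from it to $S_k$ is a conformal map taking ends to ends and the left side to the left wall. It is unique up to a vertical translation.

Let $h$ be a GFF on $S_k$ with mean $\lambda'+2\lambda\,\mathrm{Re}\,w$. For $1\le j\le k$, let $\eta_j$ be the flow line of $h-2\lambda j$ from $-i\infty$ to $i\infty$. We write $W_k=(\eta_1,\dots,\eta_k)$. The following facts are proved in [MS1, Theorems 1.1–1.3 and 1.5, Sections 6–7]. They are summarized in [MS2, Section 2.2], and the boundary values in a strip are computed in [MS2, Figure 8.2].

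**(F1)** The $\eta_j$ are disjoint simple curves that avoid the walls and are ordered from left to right. The curve $\eta_j$ is an SLE$_\kappa(2j-2;2k-2j)$, with force points next to its starting point. Given the other curves, $\eta_j$ is an SLE$_\kappa$ in the region between its neighbors.

**(F2)** Let $S^-$ and $S^+$ be the left and right components of $S_k\setminus\eta_1$. Let $f^-:S^-\to S_0$ and $f^+:S^+\to S_{k-1}$ be strip maps, and define
$$u=\begin{cases}\mathrm{Re}\,f^-&\text{on }S^-,\\ 1+\mathrm{Re}\,f^+&\text{on }S^+,\end{cases}\qquad v=\arg (f^\pm)'\ \text{ on }S^\pm .$$
The branch of the argument is the one that vanishes on the walls. Given $\eta_1$, the field $h$ is a zero-boundary GFF on $S_k\setminus\eta_1$ plus the function
$$\lambda'+2\lambda u-\chi v.\tag{2.1}$$
The other curves are flow lines of the field in $S^+$, and their images under $f^+$ form a copy of $W_{k-1}$.

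The corresponding statement holds for $\eta_k$. If $f$ is a strip map from the left component of $S_k\setminus\eta_k$ to $S_{k-1}$, the conditional mean in that component is $\lambda'+2\lambda\,\mathrm{Re}\,f-\chi\arg f'$.

### 2.2 Bi-chordal SLE and watermelons

We quote two results.

**Theorem 2.1.**

1. *([Z1]; [MS2, Theorem 6.1].) The time-reversal of an SLE$_\kappa$ is an SLE$_\kappa$.*
2. *([MS2, Theorem 4.1].) Fix $\rho\ge0$ and distinct boundary points $x,y$ of a Jordan domain. There is a unique law on pairs $(\gamma_1,\gamma_2)$ of simple curves from $x$ to $y$, meeting only at their endpoints, with the following conditional laws. Given $\gamma_2$, the curve $\gamma_1$ is an SLE$_\kappa$ in the component to the left of $\gamma_2$. Given $\gamma_1$, the curve $\gamma_2$ is an SLE$_\kappa(0;\rho)$ in the component to the right of $\gamma_1$, with force point at $x^+$.*

**Proposition 2.2.** *Suppose that $k$ disjoint random simple curves join the ends of $S_k$, and that each is an SLE$_\kappa$ between its neighbors given the others. Then they have the law of $W_k$. Consequently $W_k$, as a random set, is invariant under vertical translations, under $w\mapsto\bar w$, and under $w\mapsto k+b-\bar w$.*

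*Proof.* We use induction, the case $k=1$ being clear. Let $k\ge2$ and call the curves $\gamma_1,\dots,\gamma_k$.

Given $\gamma_1$, the other curves have the resampling property in the component to its right. By induction they form a conformal image of $W_{k-1}$. In particular, $\gamma_2$ is an SLE$_\kappa(0;2k-4)$ given $\gamma_1$. Given $\gamma_2$, the curve $\gamma_1$ is an SLE$_\kappa$ in the component to its left. Theorem 2.1(2) determines the law of $\gamma_1$, and hence the law of the whole system. By (F1), this is the law of $W_k$.

Each of the listed maps preserves the resampling property. For $w\mapsto\bar w$ this uses Theorem 2.1(1). The symmetries follow from uniqueness. ∎

### 2.3 Closed sets and conformal maps

For closed sets $X,Y\subseteq\mathbf C$, let $d(X,Y)$ be the Hausdorff distance between $X\cup\{\infty\}$ and $Y\cup\{\infty\}$ in the spherical metric. This makes the closed sets a compact metric space. Convergence in law always refers to $d$. A small translation moves all closed sets by a uniformly small amount.

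If $g$ is univalent on $B(0,R)$ and $g(0)=0$, Koebe's theorems give
$$g(B(0,R))\supseteq B\big(0,\tfrac14|g'(0)|R\big),\qquad |g(\zeta)-g'(0)\zeta|\le C|g'(0)|\frac{|\zeta|^2}R\quad\text{for }|\zeta|\le \tfrac R2.\tag{2.2}$$

**Lemma 2.3.** *Let $g$ be as above, and let $X,Y$ be closed sets with $Y\cap g(B(0,R))=g(X\cap B(0,R))$. Then $d(X,Y)\to0$ as $R\to\infty$ and $g'(0)\to1$, uniformly in $X$, $Y$ and $g$.*

*Proof.* By (2.2), both $g$ and $g^{-1}$ converge to the identity uniformly on any fixed disk. Points outside a large disk are close to $\infty$, which has been added to both sets. ∎

### 2.4 Idea of the proof

This subsection is informal. Fix a point $w$ in the bulk of $S_k$. Remove an outermost curve of $W_k$, and map what is left to $S_{k-1}$. We will show that this map is very close to a translation near $w$. The errors in its derivative are summable in $k$, so repeated removals hardly distort the picture near $w$.

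The errors in the position of $w$ behave differently. Their variances add up to a logarithm, so they randomize the position of $w$ modulo one. We control the integer part of the position by choosing the side from which to remove each curve.

The obstacle to the one-step estimate is the winding term $v$ in (2.1). A deterministic curve can make $v$ large and of either sign, so a bound on (2.1) says little about the location of the curve. Time-reversal lets us bound $u$ and $v$ separately.

## 3 Removing one curve

In this section we estimate the map $f^+$ of (F2). Write $\eta=\eta_1$ and
$$\delta(w)=\mathrm{Re}\,w-u(w).$$
For $\phi\in C_0^\infty(S_k)$, put
$$V(\phi)=G_{S_k}(\phi,\phi)-G_{S_k\setminus\eta}(\phi,\phi),$$
so that $0\le V(\phi)\le G_{S_k}(\phi,\phi)$.

### 3.1 Time-reversal and the winding term

**Lemma 3.1.** *For every $\phi\in C_0^\infty(S_k)$ we have $\mathbf E(\delta,\phi)=0$. Moreover, for $x,s>0$,*
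$$\mathbf P\Big[\max\big(2\lambda|(\delta,\phi)|,\ \chi|(v,\phi)|\big)\ge x,\ \ V(\phi)\le s\Big]\le4e^{-x^2/2s}.$$

*Proof.* Let $Y_\pm=(2\lambda\delta\pm\chi v,\phi)$. By (2.1), conditioning on $\eta$ changes the mean of $(h,\phi)$ by $-Y_+$ and lowers its variance by $V(\phi)$. Computing the mean and the Laplace transform of $(h,\phi)$ by conditioning on $\eta$ gives
$$\mathbf EY_+=0,\qquad \mathbf E\exp\big(tY_+-\tfrac12t^2V(\phi)\big)=1\quad\text{for all }t\in\mathbf R.\tag{3.1}$$

By Proposition 2.2, the reflected set $\bar\eta$ has the same law as $\eta$. The functions associated with $\bar\eta$ are $\delta(\bar w)$ and $-v(\bar w)$. Applying (3.1) to $\bar\eta$ and the test function $\phi(\bar w)$ shows that (3.1) also holds for $Y_-$.

Markov's inequality with $t=\pm x/s$ now gives
$$\mathbf P[\,|Y_\pm|\ge x,\ V(\phi)\le s\,]\le2e^{-x^2/2s}.$$
The lemma follows because $2\lambda(\delta,\phi)$ and $\chi(v,\phi)$ are the half-sum and half-difference of $Y_+$ and $Y_-$. ∎

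Let $N(w)$ be the number of curves of $W_k$ that pass to the left of $w$.

**Lemma 3.2.** *For every $w\in S_k$,*
$$\mathbf EN(w)\le\mathrm{Re}\,w\qquad\text{and}\qquad \mathbf E[k-N(w)]\le k+b-\mathrm{Re}\,w.$$

*Proof.* The function $\delta$ is bounded and is continuous off $\eta$, and $\eta$ almost surely misses a given point. So $\mathbf E\delta(w)$ is continuous in $w$, and it vanishes by Lemma 3.1. By (F2) and induction on $k$,
$$\mathbf E[N(w)\mid\eta]\le\mathbf 1_{\{w\in S^+\}}\big(1+\mathrm{Re}\,f^+(w)\big)\le u(w).$$
Taking expectations proves the first bound. The second follows by symmetry. ∎

### 3.2 The one-step estimate

We use the branch of $\log (f^+)'$ that is real on the right wall. Its imaginary part is $v$.

**Proposition 3.3.** *For each $\theta>0$ there is $k_0$ such that the following holds for $k\ge k_0$ and every $z$ in the $\theta$-bulk of $S_k$. With probability at least $1-\exp(-k^{1/5})$, we have $z\in S^+$ and*
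$$|\mathrm{Re}\,f^+(z)-\mathrm{Re}\,z+1|\le k^{-1/4},\qquad|\log (f^+)'(z)|\le k^{-5/4}.$$

*Proof.* Constants in this proof depend only on $\theta$ and $\kappa$. Let $B_r=B(z,r\theta k)$. Let $\phi$ be a nonnegative radial bump function of integral one supported in $B_{1/4}$, obtained from a fixed function by translating and scaling by $k$. By scaling, $G_{S_k}(\phi,\phi)\le C$.

*Step 1: positivity.* Let $q=\delta+1$. On $S^-$ we have $u\le b<1$, so $q(w)\ge\mathrm{Re}\,w$ there.

On $S^+$ the function $q$ is bounded and harmonic. Its boundary values are $\mathrm{Re}\,w$ on $\eta$ and $1$ on the right wall. Let $\beta$ be the point at which a Brownian motion started from $w$ exits $S^+$. Then
$$q(w)\ge\mathbf E_w[\mathrm{Re}\,\beta;\ \beta\in\eta]\qquad\text{for }w\in S^+.\tag{3.2}$$

Suppose that $B_{1/2}\not\subseteq S^+$. The closure of $S^-$ is connected and contains the left wall, so it crosses the annulus $B_{3/4}\setminus B_{1/2}$. A Brownian motion started in $B_{1/4}$ then hits this set before leaving $B_{3/4}$ with probability bounded below. Points of $B_{3/4}$ have real part at least $\theta k/4$. Together with the bound on $S^-$, (3.2) shows that $q\ge ck$ on $B_{1/4}\setminus\eta$. Hence $(\delta,\phi)\ge ck-1$.

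*Step 2: a rough bound.* Let $E$ be the event $\{|(\delta,\phi)|\le k^{1/8}\}$. Lemma 3.1 with $s=C$ gives
$$\mathbf P[E^c]\le4\exp(-ck^{1/4}).$$
For large $k$, Step 1 shows that $B_{1/2}\subseteq S^+$ on $E$. Then $q$ is positive and harmonic in $B_{1/2}$, and $q(z)=(\delta,\phi)+1$. By Harnack's inequality, $q\le Ck^{1/8}$ on $B_{1/4}$.

*Step 3: improving the variance.* For $w'\in B_{1/4}$ and $\zeta\in S_k\setminus B_{1/2}$, the Green's function of the strip satisfies
$$G_{S_k}(\zeta,w')\le C\,\frac{\mathrm{Re}\,\zeta}k.$$
On $E$, and for $w,w'\in B_{1/4}$, we therefore get from (3.2) that
$$0\le G_{S_k}(w,w')-G_{S^+}(w,w')=\mathbf E_w[G_{S_k}(\beta,w');\ \beta\in\eta]\le \frac{Cq(w)}k\le Ck^{-7/8}.$$
The functions $\phi$, $k\partial_1\phi$ and $k\partial_2\phi$ are supported in $B_{1/4}$ and have bounded $L^1$ norms. So $V\le Ck^{-7/8}$ on $E$ for each of them.

Apply Lemma 3.1 to these three functions, with $s=Ck^{-7/8}$ and $x=k^{-1/3}$. On $E$, both $\delta$ and $v$ are harmonic in $B_{1/2}$. The mean value property shows that, outside an event of probability $\mathbf P[E^c]+12\exp(-ck^{5/24})$,
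$$|\delta(z)|+|v(z)|+k|\nabla\delta(z)|\le Ck^{-1/3}.$$

Finally, $\delta(z)=\mathrm{Re}\,z-1-\mathrm{Re}\,f^+(z)$ and $|\nabla\delta(z)|=|(f^+)'(z)-1|$. The bound on $v(z)$ shows that our branch of the logarithm is the principal one at $z$. Both claims follow for large $k$. ∎

By symmetry, the proposition also applies to the removal of $\eta_k$. With $f$ as in (F2), the first inequality then reads $|\mathrm{Re}\,f(z)-\mathrm{Re}\,z|\le k^{-1/4}$.

## 4 Removing many curves

We now iterate Proposition 3.3 and prove that $W_k$ has a local limit in the bulk.

### 4.1 The exploration

The state at level $k$ is a point $\ell_k\in[0,k+b]$. Its offset from the center is
$$s_k=\ell_k-\tfrac12(k+b).$$
Let $(U_k)$ be independent uniform variables on $[0,1]$. Step $k$ leads from $\ell_k$ to $\ell_{k-1}$ as follows.

- If $s_k\ge U_k/k$, remove the leftmost curve of the current copy of $W_k$. Otherwise remove the rightmost curve. Call the removed curve $\zeta_k$.
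- Let $f_k$ be a strip map to $S_{k-1}$ from the *remaining component*. This is the component to the right of $\zeta_k$ in the first case, and to its left in the second.
- If $\ell_k$ is in the closure of the remaining component, normalize $f_k$ so that $f_k(\ell_k)$ is real, and put $\ell_{k-1}=f_k(\ell_k)$. Otherwise use any fixed measurable normalization, and let $\ell_{k-1}$ be the endpoint of $[0,k-1+b]$ on the side that was removed.

By (F2) and vertical translation invariance, the images under $f_k$ of the other curves form a copy of $W_{k-1}$ that is independent of the steps made so far. Hence $(\ell_k)$ is a Markov chain with decreasing index.

Its transition kernels are Feller. Indeed, the probability of choosing either side is continuous in $\ell_k$. For a fixed side and a fixed $\zeta_k$, the point $\ell_{k-1}$ is also continuous in $\ell_k$.

Call step $k$ *good* if $\ell_k$ is in the remaining component and the inequalities of Proposition 3.3, or their mirror images, hold at $\ell_k$. After a good step,
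$$s_{k-1}=s_k\mp\tfrac12+e_k,\qquad|e_k|\le k^{-1/4},\tag{4.1}$$
with the minus sign if the leftmost curve was removed.

Start the exploration at level $K$ from a real point $w$, and stop it at level $M<K$. We use the following notation:

- $\mathcal A$ is the event that steps $K,\dots,M+1$ are all good;
- $J$ is the number of curves removed on the left;
- $F=f_{M+1}\circ\cdots\circ f_K$, a strip map from the unexplored region $\Omega\subseteq S_K$ to $S_M$;
- $\varepsilon_M=\sum_{k>M}\exp(-k^{1/5})$.

**Lemma 4.1.** *Fix $\theta\in(0,1/4)$. Let $M$ be large depending on $\theta$, let $K$ be large depending on $\theta$ and $M$, and let $w$ be in the $\theta$-bulk. Then $\mathbf P[\mathcal A]\ge1-\varepsilon_M$, and on $\mathcal A$,*
$$|s_M|\le\tfrac12+2M^{-1/4},\qquad|\log F'(w)|\le4M^{-1/4}.$$

*Proof.* Consider the exploration while all its steps are good.

As long as $|s_k|>1$, the curve is removed on the side farther from $\ell_k$. By (4.1), the distance from $\ell_k$ to the nearer wall then changes by at most $k^{-1/4}$. These changes add up to at most $2K^{3/4}$, so this distance stays above $\theta K/2$. In particular $k+b\ge\theta K$ throughout this phase. The phase therefore ends well before level $M$.

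Once $|s_k|\le1$, the rule for choosing the side and (4.1) give
$$|s_{k-1}|\le\tfrac12+2k^{-1/4}\le1.$$

In both phases $\ell_k$ is in the $\theta/2$-bulk. Proposition 3.3 thus applies at every step up to and including the first one that is not good. This gives the bound on $\mathbf P[\mathcal A]$. The bound on $\log F'(w)$ follows by summing $k^{-5/4}$ over $k>M$. ∎

### 4.2 The position is forgotten

**Lemma 4.2.** *In the setting of Lemma 4.1, for each $T>0$ there is a constant $C$, independent of $K$, $M$ and $w$, such that*
$$\big|\mathbf E[e^{it(J+\ell_M)};\mathcal A]\big|\le C\Big(M^{-1/4}+(M/K)^{t^2/8\lambda^2}\Big)\qquad\text{for }|t|\le T.$$

*Proof.* Let $h$ be the field on $S_K$ that generates the curves. Let $\phi$ be a radial bump function of integral one supported in $B(w,M/20)$, obtained from a fixed function by translating and scaling by $M$. If a simply connected domain $D$ contains this disk, then
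$$G_D(\phi,\phi)=\log\big(\mathrm{CR}(w;D)/M\big)+c_0$$
for an absolute constant $c_0$. So the variance of $(h,\phi)$ is at least $\log(\theta K/M)+c_0$.

On $\mathcal A$, Lemma 4.1 and (2.2) show that $\Omega\supseteq B(w,M/20)$. Now condition on the exploration and iterate (F2). On $\mathcal A$, the variable $(h,\phi)$ is conditionally Gaussian with mean
$$\lambda'+2\lambda(J+\ell_M)-\chi\arg F'(w)=\lambda'+2\lambda(J+\ell_M)+O(M^{-1/4}).$$
To find its conditional variance, note that
$$\mathrm{CR}(w;\Omega)=\frac{\mathrm{CR}(\ell_M;S_M)}{|F'(w)|}=\frac{2M}\pi\big(1+O(M^{-1/4})\big).$$
The conditional variance is therefore $c_1+O(M^{-1/4})$, for an absolute constant $c_1$.

With $\tau=t/2\lambda$, we obtain
$$\mathbf Ee^{i\tau(h,\phi)}=e^{i\tau\lambda'-\tau^2c_1/2}\,\mathbf E[e^{it(J+\ell_M)};\mathcal A]+O(M^{-1/4})+O(\varepsilon_M).$$
The left side has modulus at most $C(M/K)^{\tau^2/2}$, and $\varepsilon_M\le M^{-1/4}$ for large $M$. ∎

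**Proposition 4.3.** *There is a law $\Lambda$ on closed sets such that, for each $\theta>0$, the law of $W_K-w$ tends to $\Lambda$ as $K\to\infty$, uniformly over $w$ in the $\theta$-bulk. It is invariant under translations, $z\mapsto-z$ and $z\mapsto\bar z$.*

*Proof.* We may assume that $\theta<1/4$ and that $w$ is real. All limits in this proof are taken as $K\to\infty$ and then $M\to\infty$, uniformly in $w$.

Since $J$ is an integer, Lemma 4.2 with $t\in2\pi\mathbf Z\setminus\{0\}$ shows that $s_M$ modulo one becomes uniform. By Lemma 4.1, every limit law of $s_M$ is supported in $[-\frac12,\frac12]$. Hence $s_M$ converges in law to a uniform variable $U$ on $[-\frac12,\frac12]$.

Let $W^{(M)}$ be the image under $F$ of the unexplored curves. It is a copy of $W_M$ that is independent of the exploration. On $\mathcal A$, apply Lemma 2.3 to
$$g(\zeta)=F^{-1}(\ell_M+\zeta)-w\qquad\text{on }B(0,M/3).$$
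This gives
$$d\big(W_K-w,\ W^{(M)}-\ell_M\big)\to0\quad\text{in probability.}$$
Let $\Lambda_M$ be the law of $W_M-\frac12(M+b)-U$, with $U$ independent of $W_M$. We have shown that the Prokhorov distance between $\Lambda_M$ and the law of $W_K-w$ tends to zero.

Since $\Lambda_M$ depends on neither $K$ nor $w$, the laws of $W_K-w$ satisfy the Cauchy criterion. Their limit does not depend on $\theta$, because the bulks are nested.

Replacing $w$ by $w+z$ proves translation invariance. The other symmetries follow from Proposition 2.2. ∎

We also need a law of large numbers.

**Lemma 4.4.** *For $w$ in the $\theta$-bulk of $S_k$, we have $(N(w)-\mathrm{Re}\,w)/k\to0$ in probability as $k\to\infty$, uniformly in $w$.*

*Proof.* Fix $\theta'\in(0,\theta/4)$. Run the exploration from $\mathrm{Re}\,w$, but always remove the leftmost curve, and stop when $\ell_m<\theta'k$.

While the steps are good, the distance from $\ell_m$ to the right wall changes by at most $2k^{3/4}$ in total. So $\ell_m$ stays in the $\theta'$-bulk of $S_m$, and $m+b\ge\theta k/2$. By Proposition 3.3, all steps are good with probability tending to one.

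Each good step removes a curve lying to the left of the marked point, and lowers $\ell_m$ by at most $1+m^{-1/4}$. Hence
$$N(w)\ge\mathrm{Re}\,w-\theta'k-2k^{3/4}$$
with probability tending to one. The mirror image of this argument gives the matching upper bound. Since $\theta'$ is arbitrary, the lemma follows. ∎

## 5 The limit is a Gibbs line ensemble

So far $\Lambda$ is only a law on closed sets. In this section we identify its curves by starting the exploration from $k=\infty$.

**Proposition 5.1.** *A sample $\Gamma_0$ from $\Lambda$ is a Gibbs line ensemble. Moreover, $t^{-1}N_{\Gamma_0}(tz)\to|\mathrm{Re}\,z|$ in probability for every $z$.*

*Proof.*

*Step 1: an exploration from infinity.* Start the chain at level $K$ with $s_K=0$. The state spaces are compact, so along a subsequence of values of $K$ the law of $\ell_k$ converges for every $k$. By the Feller property, the limits are consistent with the transition kernels. Kolmogorov's extension theorem gives a process $(\ell_k,U_k,\zeta_k)_{k\ge1}$ that follows the rule of Section 4.1 at every step.

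By Lemma 4.1, $\mathbf P[|s_k|>1]\le\varepsilon_k$ for large $k$. The Borel–Cantelli lemma and Proposition 3.3 then show that, almost surely, for all large $k$ we have $|s_k|\le1$ and step $k$ is good.

Let $\iota_k=f_k^{-1}:S_{k-1}\to S_k$. Let $\mathcal G_k$ be the $\sigma$-algebra generated by $\ell_k$ and the steps with index greater than $k$. Let $W^{(k)}$ consist of the curves
$$\iota_k\circ\cdots\circ\iota_{m+1}(\zeta_m),\qquad 1\le m\le k,$$
where the curve with $m=k$ is $\zeta_k$ itself. By (F2) and induction on $k$, the conditional law of $W^{(k)}$ given $\mathcal G_k$ is that of $W_k$.

*Step 2: embedding the strips in the plane.* For $K>k$, define
$$g_{k,K}=\iota_K\circ\cdots\circ\iota_{k+1}-\ell_K .$$
For all large $k$, this univalent map sends $\ell_k$ to $0$ and satisfies $|\log g_{k,K}'(\ell_k)|\le4k^{-1/4}$. In particular, the family $(g_{k,K})_K$ is locally bounded.

For $K'>K$ we have
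$$g_{k,K'}=g_{K,K'}(\ell_K+g_{k,K}).$$
By (2.2), $g_{K,K'}(\ell_K+\cdot)$ tends to the identity locally uniformly as $K\to\infty$, uniformly in $K'$. Hence $g_{k,K}$ converges locally uniformly to a univalent map $g_k:S_k\to\mathbf C$. This extends to all $k$ by composition.

The map $g_k$ is $\mathcal G_k$-measurable, and $g_{k-1}=g_k\circ\iota_k$. For large $k$ we have $g_k(\ell_k)=0$, and $g_k'(\ell_k)\to1$. By (2.2), the domains $g_k(S_k)$ increase to $\mathbf C$.

*Step 3: the lines.* Let $\Gamma_0=\{g_k(\zeta_k):k\ge1\}$. Then
$$\Gamma_0\cap g_k(S_k)=g_k(W^{(k)}).\tag{5.1}$$

For every $K\ge k$, the curve $g_k(\zeta_k)$ is the image under $g_K$ of a curve joining the ends of $S_K$. It therefore leaves every compact subset of $g_K(S_K)$ in both directions. As these domains exhaust $\mathbf C$, it is a line.

By (5.1), the lines are disjoint, locally finite and linearly ordered. Since $|s_k|\le1$ eventually, (4.1) shows that infinitely many curves are removed on each side. So $\Gamma_0$ is a line ensemble.

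Lemma 2.3 and (5.1) give $d(\Gamma_0,W^{(k)}-\ell_k)\to0$. By Proposition 4.3, the law of $\Gamma_0$ is $\Lambda$.

*Step 4: the Gibbs property.* Given $\mathcal G_k$, the lines outside $g_k(S_k)$ are fixed and the $k$ lines inside form a conformal image of $W_k$. By (F1), equation (1.1) holds when both sums are restricted to these $k$ lines. Letting $k\to\infty$ and using monotone convergence proves (1.1).

*Step 5: the density.* Fix $z$ and a large constant $L$, and take $k=\lfloor Lt\rfloor$. By (2.2), for large $t$ the point $tz$ lies in $g_k(S_k)$, and
$$g_k^{-1}(tz)=\ell_k+tz+O(t|z|^2/L)+o(t).$$
This point and $\ell_k$ are $\mathcal G_k$-measurable and lie in the $\frac14$-bulk. The lines that separate $0$ from $tz$ are the images of the curves of $W^{(k)}$ that separate these two points. Lemma 4.4 therefore gives
$$N_{\Gamma_0}(tz)=t|\mathrm{Re}\,z|+O(t|z|^2/L)+o(t)$$
in probability. We conclude by letting $L\to\infty$. ∎

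Together, Propositions 4.3 and 5.1 prove Theorem 1.2.

## 6 Proof of Theorem 1.1

Let $\Gamma$ be any Gibbs line ensemble. We first show that its finite blocks are watermelons, and then pass to the limit.

### 6.1 Finite blocks

Taking $F=\mathbf 1_{\{0\in\eta\}}$ in (1.1) shows that $0\notin\Gamma$ almost surely. By local finiteness, $0$ lies between two consecutive lines.

A *$K$-block* is a set of $K$ consecutive lines. Its *gap* is the region between the two lines adjacent to it. Exactly $K+1$ of the $K$-blocks have a gap containing $0$. Choose one of them uniformly, and toss a fair coin to designate the left side of its gap.

Let $f$ be the strip map from this gap to $S_K$ with $f(0)$ real, and put
$$w_K=f(0),\qquad a_K=f'(0).$$
Let $\mathcal H_K$ be the $\sigma$-algebra generated by the gap, its left side, and the lines outside the block. Then $f$, $w_K$ and $a_K$ are $\mathcal H_K$-measurable.

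**Lemma 6.1.** *Given $\mathcal H_K$, the image of the block under $f$ has the law of $W_K$. Moreover,*
$$\limsup_{K\to\infty}\ \mathbf P[w_K\text{ is not in the }\theta\text{-bulk}]\le4\sqrt\theta.$$

*Proof.* Fix $1\le m\le K$. A pair consisting of a line $\eta\in\Gamma$ and one of the two orientations of the order determines a $K$-block in which $\eta$ is the $m$-th line from the left. So the expectation of a function $\Phi\ge0$ of the chosen oriented block and the outside lines equals
$$\frac1{2(K+1)}\,\mathbf E\sum_{\eta\in\Gamma}\ \sum_{\text{orientations}}\mathbf 1_{\{0\in\text{gap}\}}\,\Phi .$$
Replacing $\eta$ by a sample from $\mu_\eta$ does not change the gap, the orientation or any other line. By (1.1), it does not change this expectation.

It follows that, given $\mathcal H_K$ and the other lines of the block, the $m$-th line is an SLE$_\kappa$ between its neighbors. This holds for every $m$. The first claim now follows from Proposition 2.2.

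Let $I$ be the number of lines of the block to the left of $0$. By construction, $I$ is uniform on $\{0,\dots,K\}$. By the first claim and Lemma 3.2, $\mathbf E[I\mid\mathcal H_K]\le w_K$. Therefore
$$\mathbf P[w_K<\theta K]\le\mathbf P[I\le\sqrt\theta K]+\mathbf P[I>\sqrt\theta K,\ w_K<\theta K]\le2\sqrt\theta+\frac1{K+1}.$$
The same bound holds at the right wall. ∎

### 6.2 Passing to the limit

*Proof of Theorem 1.1.* Part 2 is contained in Proposition 4.3.

By Proposition 5.1, $\Lambda$ is Gibbs. Condition (1.1) is preserved by complex linear maps and by mixtures. So every ensemble of the form $a^{-1}\Gamma_0$ is Gibbs.

Conversely, let $\Gamma$ be Gibbs, and let $W$ be the image of the chosen $K$-block under $f$. When $w_K$ is in the $\theta$-bulk, the map
$$g(\zeta)=a_Kf^{-1}(w_K+\zeta)$$
is univalent on $B(0,\theta K)$, with $g(0)=0$ and $g'(0)=1$. Lemmas 2.3 and 6.1 give
$$d(a_K\Gamma,\ W-w_K)\to0\quad\text{in probability.}$$
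By Theorem 1.2 and Lemma 6.1, it follows that for every continuous function $\Psi$ on closed sets,
$$\mathbf E[\Psi(a_K\Gamma)\mid\mathcal H_K]\to\int\Psi\,d\Lambda\quad\text{in probability.}\tag{6.1}$$

In particular, $|a_K|\,\mathrm{dist}(0,\Gamma)$ converges in law to $\mathrm{dist}(0,\Gamma_0)$. Both distances lie in $(0,\infty)$ almost surely, so $(a_K)$ is tight in $\mathbf C\setminus\{0\}$.

Pass to a subsequence along which $a_K$ converges in law to some $a$. Since $a_K$ is $\mathcal H_K$-measurable, (6.1) shows that $(a_K,a_K\Gamma)$ converges in law to a pair $(a,\Gamma_0)$ of independent variables with $\Gamma_0\sim\Lambda$. Finally, $\Gamma=a_K^{-1}(a_K\Gamma)$, and the map $(a,X)\mapsto a^{-1}X$ is continuous. So $\Gamma$ has the law of $a^{-1}\Gamma_0$. This proves part 1.

For part 3, we have $N_{a^{-1}\Gamma_0}(tz)=N_{\Gamma_0}(taz)$, so the convergence follows from Proposition 5.1 by conditioning on $a$. The values of $|\mathrm{Re}(az)|$ at $z=1$, $i$ and $1+i$ determine $a$ up to sign. ∎

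## 7 Labelled ensembles

In this final section we prove Theorem 1.3. The point is that the number of curves to the left of a given point of $S_K$ is not concentrated near any single value.

**Lemma 7.1.** *For each $\theta\in(0,1/4)$ and $L>0$,*
$$\lim_{K\to\infty}\ \sup_{w,x}\ \mathbf P[\,|N(w)-x|\le L\,]=0,$$
*where the supremum is over $w$ in the $\theta$-bulk of $S_K$ and $x\in\mathbf R$.*

*Proof.* Run the exploration of Section 4.1 down to level $M$. On $\mathcal A$ we have $J\le N(w)\le J+M$, and so $|N(w)-(J+\ell_M)|\le M+1$.

Put $L'=L+M+1$. Esseen's concentration inequality, applied to the law of $J+\ell_M$ restricted to $\mathcal A$, gives
$$\mathbf P[\,|N(w)-x|\le L\,]\le\varepsilon_M+CL'\int_{|t|\le1/L'}\big|\mathbf E[e^{it(J+\ell_M)};\mathcal A]\big|\,dt .$$
By Lemma 4.2 and dominated convergence, the upper limit of the right side as $K\to\infty$ is at most $\varepsilon_M+CM^{-1/4}$, uniformly in $w$ and $x$. We conclude by letting $M\to\infty$. ∎

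*Proof of Theorem 1.3.* Suppose that such a sequence $(\eta_i)$ exists. Almost surely $0$ lies between $\eta_I$ and $\eta_{I+1}$ for some integer $I$. Choose $L$ so that $\mathbf P[|I|\le L]\ge1/2$.

For $m>L$, condition on all lines with $|i|>m$, and put $K=2m+1$. Map the region between $\eta_{-m-1}$ and $\eta_{m+1}$ to $S_K$ by a strip map, with $\eta_{-m-1}$ on the left. By Proposition 2.2, the remaining lines become a copy of $W_K$.

On the event $|I|\le L$, the origin lies in this region. Its image $w$ is determined by the conditioning, and $|N(w)-(m+1)|\le L$. We bound the conditional probability of this last event in two cases.

- If $w$ is in the $\frac18$-bulk, it is $o(1)$ as $m\to\infty$, by Lemma 7.1.
- If $w$ is not in the $\frac18$-bulk, it is at most $\frac14+o(1)$, by Lemma 3.2 and Markov's inequality.

Hence $\mathbf P[|I|\le L]\le1/4$, a contradiction. ∎

**Remark 7.2.** We have not treated $\kappa\ge4$, or families of lines that are not linearly ordered. The linear order is what makes every finite block a watermelon.
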